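\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[A germ theorem in arbitrary codimension]{A germ theorem for CR manifolds\\ of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
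\begin{abstract}
We consider local equivalences between real-analytic CR manifolds of any codimension that are essentially finite and of finite type. We prove that they extend to neighbourhoods of uniform size, unless one of the manifolds contains a nonconstant CR image of a model of the other. When the Levi form is fundamental, the models are the tangent quadrics. The extension is a holomorphic correspondence in general, and a map when the target is finitely nondegenerate.

Under the same hypothesis, local equivalences into a compact manifold continue along all paths, and the stability groups of a finitely nondegenerate manifold are compact and linearizable. This extends theorems of Pinchuk, Vitushkin and Kruzhilin--Loboda, with no assumption of pseudoconvexity or algebraicity.

An example shows that nonsphericity alone does not give continuation across weakly pseudoconvex points.
\end{abstract}
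\maketitle

\section{Introduction}
A hermitian map $H\colon\C^n\times\C^n\to\C^k$ defines the quadric $Q=\{\im w=H(z,z)\}\subset\C^{n+k}$. The local automorphisms of $Q$ fixing the origin never form a normal family, because they include the dilations. They may also have poles arbitrarily close to the origin. This happens for the sphere, and more generally for the quadrics with Kaup's symmetry property \cite{Kaup}, whose Levi-Tanaka algebras were studied by Altomani and Medori \cite{AM}. One would like to know which other CR manifolds behave in this way.

Among strictly pseudoconvex real-analytic hypersurfaces only the spherical ones do. For nonspherical $M$ and $M'$, with $M'$ compact, Pinchuk \cite{Pin} proved that every local equivalence continues along all paths in $M$. Vitushkin's germ theorem says that local equivalences extend to a neighbourhood independent of the map, and carries Pinchuk's result from $\C^N$ to complex manifolds \cite{Vit,VEK}. Kruzhilin and Loboda \cite{KL} linearized the stability group.

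These results rest on Chern--Moser theory. Beyond its range, continuation theorems were obtained for algebraic targets \cite{Sha,HS} and for products of strictly convex hypersurfaces \cite{ST}; see also \cite{Park}, where compactness of the stability groups is assumed. For nonalgebraic targets the problem is listed as open in \cite[\S5]{PSS} as soon as $M$ has one weakly pseudoconvex point.

In this paper we treat real-analytic CR manifolds of any codimension and any Levi signature that are essentially finite and of finite type. They include all those with nondegenerate and fundamental Levi form, and all compact real-analytic hypersurfaces of $\C^N$. To such a manifold we attach \emph{models}: tangent quadrics in the first case, and hypersurfaces $\im w=P(z,\bar z)$ with $P$ a polynomial in the second. We prove that \emph{if neither of $M$, $M'$ contains a nonconstant CR image of a model of the other, then the local equivalences from $M$ to $M'$ extend to neighbourhoods of locally uniform size} (Theorem~\ref{thm:main}). They extend as maps if $M'$ is finitely nondegenerate, and as correspondences in general. Continuation along paths and linearization follow (Corollaries~\ref{cor:paths} and~\ref{cor:groups}).

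For strictly pseudoconvex hypersurfaces our hypothesis is exactly nonsphericity. If the Levi forms are fundamental, it suffices that $M$ and $M'$ contain no complex curve and no piece of the CR sphere $S^3$. The question of \cite{PSS} gets a positive answer for every source without complex curves and an open dense set of targets (Proposition~\ref{prop:cases}, Remark~\ref{rem:generic}). We do not decide it for the remaining targets in $\C^N$. For targets in complex manifolds we show that the answer can be negative.

The proof uses no normal form. We follow the determinant $D$ of the inverse of the map induced on $TM/HM$. If a germ has small radius of extension $r$, then at scale $r$ the function $D$ is close to a nonconstant polynomial, and the germ continues away from the zeros of that polynomial. We can thus pass to a larger scale, where $|D|$ is larger. Iterating, we find $|D|\leq Cr^\beta$. The same inequality for the inverse germ bounds $|D|$, and hence $r$, from below.

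\section{CR manifolds and their models}
All CR manifolds and CR maps are real-analytic. A CR manifold of type $(n,k)$, that is, of CR dimension $n\geq1$ and CR codimension $k\geq1$, is regarded as a generic submanifold of a complex manifold of dimension $N=n+k$. CR maps are then restrictions of holomorphic maps. A \emph{local equivalence} is a germ of biholomorphism $(M,x)\to(M',x')$. Our general reference is \cite{BER}.

\begin{defn}
Let $\mathcal D_j$ be the module of germs at $x\in M$ of real-analytic vector fields spanned by the brackets of length at most $j$ of sections of $HM$, with $\mathcal D_0=0$. The manifold is of \emph{finite type} at $x$ if some $\mathcal D_s$ contains all germs. The least such $s$ is the \emph{kind} of $M$ at $x$.
\end{defn}

Let $I_x$ be the ideal of functions vanishing at $x$, and put
\[
\gm(x)=\bigoplus_{j=1}^s\gm_{-j},\qquad \gm_{-j}=\mathcal D_j/(\mathcal D_{j-1}+I_x\mathcal D_j).
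\]
This is a graded nilpotent Lie algebra generated by $\gm_{-1}=H_xM$ (cf.~\cite{AMY}). Where the $\mathcal D_j$ have constant rank it is the negative part of the Levi-Tanaka algebra \cite{MN}. Let $M_x$ be its simply connected group, with the left-invariant CR structure defined by $H_xM$. The kind is $2$ precisely when the Levi form is fundamental, and then $M_x$ is the quadric of the Levi form.

\begin{defn}
If $k=1$ and the kind $s$ at $x$ is larger than $2$, the \emph{models} of $M$ at $x$ are the hypersurfaces $\{\im w=P(z,\bar z)\}\subset\C^N$, where $P$ is a real polynomial of degree at most $s$ that is not pluriharmonic. In all other cases the only model at $x$ is $M_x$.

We say that $M'$ \emph{contains a model of} $M$ if there is a nonconstant CR map to $M'$ from a connected open subset of a model of $M$ at some point. The map need not be an immersion.
\end{defn}

A \emph{polynomial threefold} is a Levi nondegenerate open piece of a hypersurface $\{\im w=P(z,\bar z)\}\subset\C^2$, with $P$ a polynomial.

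\begin{prop}\label{prop:cases}
Let $M$, $M'$ have the same type and contain no germ of complex curve. In each of the following cases neither contains a model of the other:
\begin{enumerate}
\item both are Levi nondegenerate hypersurfaces, nowhere locally equivalent to a quadric;
\item both have kind $2$ and contain no CR embedded open piece of $S^3$;
\item both are hypersurfaces and contain no CR embedded polynomial threefold;
\item $M'$ is a Levi nondegenerate hypersurface containing no CR embedded polynomial threefold, $M$ is connected, and there exists a local equivalence from $M$ to $M'$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $h$ be a nonconstant CR map from a Levi nondegenerate hypersurface $\hat M$ to a CR manifold without complex curves. Its holomorphic extension has constant rank near a generic point of $\hat M$. Suppose that the fibres have positive dimension. They are not tangent to $\hat M$ along an open set, since a holomorphic vector field tangent to $\hat M$ lies in the Levi kernel. So they are transversal somewhere, and $h(\hat M)$ contains the image of a full neighbourhood, hence a complex curve. Therefore $h$ is an immersion at a generic point. This proves (1).

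A nonconstant CR map on a model has nonzero differential on some complex tangent line. In a quadric, or in a hypersurface $\im w=P(z,\bar z)$, we restrict the equations to the corresponding affine line of $z$-space. We obtain a nonconstant CR map from a complex curve, which is excluded, or from a polynomial threefold, which is spherical in the case of a quadric. By the first paragraph this proves (2) and (3).

In case (4), $M'$ contains no model of $M$ and is nowhere locally a quadric. If $M$ contained a model of $M'$, an open piece of $M$ would be equivalent to a nondegenerate quadric. In each chart, this property is expressed at Levi nondegenerate points by equations that are real-analytic on the whole chart \cite{Me1,Me2}. It would thus hold at all Levi nondegenerate points of $M$, and so somewhere on $M'$.
\end{proof}

\begin{remark}\label{rem:generic}
The $m$-jets of CR embedded polynomial threefolds depend on $O(m^2)$ parameters, while containing a given one imposes about $km^3/6$ conditions on the $m$-jet of $M$. For complex curves the two numbers are $O(m)$ and $km^2/2$. For large $m$ the jets of manifolds through either kind of germ therefore lie in a closed semialgebraic set of codimension larger than $\dim M$. By jet transversality, a $C^m$-open and dense set of compact generic real-analytic submanifolds of $\C^N$ contain neither.
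\end{remark}

\section{Segre varieties}\label{s:segre}
\subsection{The Segre map}
Choose normal coordinates $Z=(z,w)\in\C^n\times\C^k$ at a point of $M$, and write $\zeta=(\chi,\tau)$. The complexification of $M$ is
\[
\M=\{w=\Phi(z,\zeta)\}=\{\tau=\bar\Phi(\chi,Z)\},\qquad \Phi(z,0,\tau)=\Phi(0,\chi,\tau)=\tau,
\]
and we identify $M$ with $\M\cap\{\zeta=\bar Z\}$. The Segre variety $\Sigma_\zeta$ is the graph of $\Phi(\cdot,\zeta)$. For an integer $\ell\geq1$ put
\[
\sigma(z,\zeta)=\big(z,(\partial_z^\beta\Phi(z,\zeta))_{|\beta|\leq\ell}\big),\quad
\bar\lambda(\zeta)=(\partial_z^\beta\Phi(0,\zeta))_{|\beta|\leq\ell},\quad
\lambda(Z)=\overline{\bar\lambda(\bar Z)}.
\]

\begin{defn}
The manifold $M$ is \emph{essentially finite} at $0$ if the germ $\lambda$ is finite for large $\ell$, and \emph{finitely nondegenerate} if it is an immersion for large $\ell$.
\end{defn}

Levi nondegenerate manifolds are finitely nondegenerate. Manifolds without complex curves are essentially finite, and hypersurfaces without complex curves are also of finite type.

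\medskip
\emph{Until Theorem~\ref{thm:main}, $M$ and $M'$ have the same type, pass through $0$ in normal coordinates, and are essentially finite and of finite type. Objects attached to $M'$ carry a prime.}
\medskip

A decreasing sequence of analytic sets is locally stationary. We can therefore fix $\ell$ so that, near the origin and for both manifolds,
\begin{equation}\label{eq:classes}
\sigma(z,\zeta)=\sigma(z,\hat\zeta)\iff\Sigma_\zeta=\Sigma_{\hat\zeta}\iff\bar\lambda(\zeta)=\bar\lambda(\hat\zeta).
\end{equation}
Arguing in the same way with tangent vectors, we also arrange that $\sigma$ is an immersion at $(z,\zeta)$ whenever $\bar\lambda$ is an immersion at $\zeta$. The germ $\sigma$ is finite, so its image is an analytic germ, and
\begin{equation}\label{eq:Theta}
\bar\lambda=\Theta\circ\sigma
\end{equation}
for a continuous map $\Theta$ on that image, with analytic graph. Hence $\Theta\circ S$ is holomorphic for every holomorphic map $S$ from a manifold into the image of $\sigma$.

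\subsection{A determinant}
On $\M$ we use the vector fields and the $\C^k$-valued forms
\begin{gather*}
L_a=\partial_{z_a}+\Phi_{z_a}\cdot\partial_w,\qquad L_{n+a}=\partial_{\chi_a}+\bar\Phi_{\chi_a}\cdot\partial_\tau\qquad(1\leq a\leq n),\\
\theta=dw-\Phi_z\,dz,\qquad\bar\theta=d\tau-\bar\Phi_\chi\,d\chi.
\end{gather*}
They satisfy $\theta=\Phi_\tau\bar\theta$, and $\Phi_\tau(0)$ is the identity.

Let $f=(f^z,f^w)$ be any local biholomorphism of $\C^N$. At the points $(Z,\zeta)\in\M$ with $Z$ in its domain, put
\[
D_f=\det\theta\big(df(Z)^{-1}\partial_{w'}\big).
\]
Thus $D_f\neq0$ if and only if $f(\Sigma_\zeta)$ is a holomorphic graph $w'=h(z')$ near $f(Z)$. In that case let $S_f$ be the value of $(z',(\partial^\beta h(z'))_{|\beta|\leq\ell})$ at $z'=f^z(Z)$. Exchanging the roles of $Z$ and $\zeta$, we define $\tilde D_g$ and $\tilde S_g$ for a local biholomorphism $g(\zeta)$.

\begin{lem}\label{lem:ode}
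There are an integer $\nu$ and holomorphic functions $b_{a,i}$ near $0\in\M$, independent of $f$, such that $D_f$ and $D_f^{2\ell}S_f$ are holomorphic, also across the zeros of $D_f$, and solve
\begin{equation}\label{eq:ode}
L_a^\nu\psi=\sum_{i<\nu}b_{a,i}\,L_a^i\psi
\end{equation}
for $a>n$. The same holds for $\tilde D_g$ and $\tilde D_g^{2\ell}\tilde S_g$, with $a\leq n$.
\end{lem}
\begin{proof}
Let $A=(L_af^z)_{a\leq n}$. Jacobi's identity for complementary minors gives $\det A=D_f\det df$. By the chain rule, for $1\leq|\beta|\leq\ell$ the function $(\det A)^{2|\beta|-1}\partial^\beta h$ is a universal polynomial in the derivatives of $f$ and in the $\partial_z^\gamma\Phi$ with $|\gamma|\leq\ell$. So $D_f$ and the components of $D_f^{2\ell}S_f$ are linear combinations of a fixed list $v=(v_1,\dots,v_q)$ of monomials in the $\partial^\gamma_z\Phi$. The coefficients are holomorphic functions of $Z$, and are annihilated by $L_a$ for $a>n$. Since $\mathcal O_{\M,0}^q$ is Noetherian, the vector $v$ satisfies a relation \eqref{eq:ode} for all large $\nu$. The other case is symmetric.
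\end{proof}

Suppose that $F=(f(Z),g(\zeta))$ maps an open piece of $\M$ into $\M'$. Then $\theta=T\,F^*\theta'$ and $\bar\theta=\tilde T\,F^*\bar\theta'$ for matrices with $\det T=D_f$ and $\det\tilde T=\tilde D_g$. Consequently
\begin{equation}\label{eq:ratio}
D_f\cdot\det\Phi'_{\tau'}\circ F=\tilde D_g\cdot\det\Phi_\tau,\qquad D_f\cdot(D'_{f^{-1}}\circ F)=1.
\end{equation}

\subsection{Admissible maps}
Following \cite{DW}, we replace a possibly multivalued $f$ by $\lambda'\circ f$. Choose a small ball $B'$ about $0$ and a small connected neighbourhood $U'$ of $0$ such that $\lambda'\colon U'\to B'$ is finite and proper, with $\lambda'^{-1}(0)=\{0\}$. Outside an analytic set $\mathcal C$ of dimension less than $N$, the image is a manifold and $\lambda'$ is an unbranched covering of it. Choose $B$ and $U$ for $M$ in the same way. We restrict $\M$ to $U\times\bar U$ and $\M'$ to $U'\times\bar U'$, where bars denote conjugation. We may assume that all our data are defined on larger neighbourhoods, and that $\det\Phi_\tau$ and $\det\Phi'_{\tau'}$ are within $1/100$ of $1$.

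The set $\mathcal Y=(\lambda'\times\bar\lambda')(\M')$ is analytic in $B'\times B'$. By \eqref{eq:classes} and its conjugate, the preimage of $\mathcal Y$ is exactly $\M'$.

\begin{defn}
Let $O$ be a connected complex manifold and $e\colon O\to\M$ a holomorphic submersion. A holomorphic map $\Lambda=(\Lambda_1,\Lambda_2)\colon O\to\mathcal Y$ is \emph{admissible} for $e$ if $\Lambda_1$ is locally a function of $Z\circ e$, $\Lambda_2$ is locally a function of $\zeta\circ e$, and both have generic rank $N$.
\end{defn}

Admissibility is preserved by analytic continuation with values in $B'\times B'$. Let $E_1$ be the proper analytic subset of $O$ where $\Lambda_1$ belongs to $\mathcal C$ or has rank less than $N$. Near a point outside $E_1$ we have $\Lambda_1=\lambda'\circ f\circ Z\circ e$ for a constant finite number of local biholomorphisms $f$ with values in $U'$. We call them the \emph{branches} of $\Lambda_1$. Define $E_2$ and the branches $g$ of $\Lambda_2$ likewise. Every pair of branches $(f,g)$ maps $\M$ into $\M'$.

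Let $u\notin E_1$, $e(u)=(Z,\zeta)$ and $\zeta'\in\bar U'$. If $\bar\lambda'(\zeta')=\Lambda_2(u)$, then each branch $f$ maps the germ of $\Sigma_\zeta$ at $Z$ into $\Sigma'_{\zeta'}$, because $\M'$ is the preimage of $\mathcal Y$. So $D_f(e(u))\neq0$ and, by \eqref{eq:classes},
\begin{equation}\label{eq:refl}
\bar\lambda'(\zeta')=\Lambda_2(u)\iff\sigma'(f^z(Z),\zeta')=S_f(e(u)).
\end{equation}

Let $D$ and $\tilde D$ be the arithmetic means of $D_f\circ e$ and $\tilde D_g\circ e$ over all branches. The next lemma is a version for correspondences of the transversality theorem of Ebenfelt and Son \cite{ES}.

\begin{lem}\label{lem:D}
The functions $D$ and $\tilde D$ extend holomorphically to $O$ and have no zeros. Wherever they are defined, the quotients of any two among $D$, $\tilde D$, $D_f\circ e$, $\tilde D_g\circ e$ are within $1/2$ of $1$. They tend to $1$, uniformly over all admissible maps, as $e(u)\to0$ and $\Lambda(u)\to0$.
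\end{lem}
\begin{proof}
Outside $E_1\cup E_2$ the assertions on quotients follow from \eqref{eq:ratio}, applied to all pairs of branches, and they extend by continuity. Hence $D$ is holomorphic without zeros off $E_1$, and $\tilde D$ off $E_2$. As they are comparable, $D^{\pm1}$ and $\tilde D^{\pm1}$ extend to the complement of $E_1\cap E_2$.

Locally, $E_1$ is a union of fibres of $Z\circ e$, and $E_2$ of fibres of $\zeta\circ e$. A common hypersurface component would be tangent to the preimage under $de$ of the span of $L_1,\dots,L_{2n}$, contrary to finite type. So $E_1\cap E_2$ has codimension at least $2$ and is removable.
\end{proof}

An \emph{admissible germ} at $x\in M$ is a holomorphic germ $\varphi\colon(\C^N,x)\to B'$ such that $(\varphi(Z),\bar\varphi(\zeta))$ is admissible for the identity of $\M$ near $x$. We write $D_\varphi$ for its function $D$. If $f$ is a local equivalence with values in $U'$, then $\lambda'\circ f$ is an admissible germ. Conversely, the branches of an admissible germ at generic points of $M$ are local equivalences.

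\section{Rescaling}
\subsection{Free nilpotent coordinates}
Let $s$ be the kind of $M$ at $0$, and $\gn$ the free complex nilpotent Lie algebra of step $s$ on generators $Y_1,\dots,Y_{2n}$, with dilations $\delta_r$. We identify $\gn$ with its simply connected group, with product $u\cdot v$, and we also regard its elements as left-invariant vector fields. The \emph{real} points of $\gn$ are those fixed by the conjugation exchanging $Y_a$ and $Y_{n+a}$. Let $\B$ be the unit ball of a conjugation-invariant hermitian norm for which the grading is orthogonal, and $\B_R=\delta_R\B$.

Substituting $L_a$ for $Y_a$ in the brackets of length at most $s$ defines a linear map $u\mapsto L_u$. For $x\in M$ put
\[
e_{x,r}(u)=\exp(L_{\delta_ru})(x)\in\M.
\]
For $r>0$, and $x$ and $\delta_ru$ small, this is a submersion taking real points to $M$. We need an analytic form of the lifting theorem of Rothschild and Stein \cite{RS}; the proof follows Goodman \cite{Go}.

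\begin{lem}
For $x$, $r$ and $\delta_ru$ small there are holomorphic vector fields $Y_a^{x,r}(u)$, analytic in $(x,r,u)$, such that $de_{x,r}(Y_a^{x,r})=rL_a$ and $Y_a^{x,0}=Y_a$.
\end{lem}
\begin{proof}
Let $\kappa(t)=(1-\exp(-t))/t$. As a power series in $r$, the derivative of $e_{x,r}$ at $u$ in the direction $v$ is $\kappa(\ad L_{\delta_ru})L_{\delta_rv}$, evaluated at $e_{x,r}(u)$. The field $Y_a$ has the value $v=\kappa(\ad u)^{-1}Y_a$ at $u$. Since $u\mapsto L_{\delta_ru}$ is a homomorphism modulo $r^{s+1}$, we get $de_{x,r}(Y_a)=rL_a+r^{s+1}R$ with $R$ analytic. Now $e_{x,r}=e_{x,1}\circ\delta_r$, and $e_{x,1}$ is a submersion near $0$. So $R=de_{x,1}(\hat R)$ with $\hat R$ analytic, and we take $Y_a^{x,r}=Y_a-r^{s+1}\delta_r^{-1}\hat R$.
\end{proof}

Along $Y_a^{x,r}$, equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:oder}
(Y_a^{x,r})^\nu\psi=\sum_{i<\nu}r^{\nu-i}\,(b_{a,i}\circ e_{x,r})\,(Y_a^{x,r})^i\psi.
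\end{equation}
It is satisfied by $D$ for $a>n$, and by $\tilde D$ for $a\leq n$. Form $Y_u^{x,r}$ from the $Y_a^{x,r}$ as we formed $L_u$. If $u_0$ is real and $\hat x=e_{x,r}(u_0)$, then
\begin{equation}\label{eq:centre}
e_{\hat x,r}(u)=e_{x,r}\big(\exp(Y^{x,r}_u)(u_0)\big),\qquad \exp(Y^{x,r}_u)(u_0)\to u_0\cdot u\quad\text{as }r\to0.
\end{equation}

We use the fields $Y_a^{x,r}$ as in the method of Segre sets \cite{BER}. Since the $Y_a$ generate $\gn$, there is a word $a_1,\dots,a_\mu$ for which the polynomial map
\begin{equation}\label{eq:word}
t\longmapsto(t_1Y_{a_1})\cdots(t_\mu Y_{a_\mu})
\end{equation}
is dominant. Follow this word by its reverse, obtaining $a_1,\dots,a_m$ with $m=2\mu$. A \emph{chain} with times $t\in\C^m$ is a broken path that follows the flows of $Y^{x,r}_{a_1},\dots,Y^{x,r}_{a_m}$ for the times $t_1,\dots,t_m$. There are arbitrarily small $t^0$ for which the chain retraces itself and, when $r=0$, its endpoint is a submersive function of $t$ at $t^0$: take a regular point of \eqref{eq:word} for the first half.

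By the implicit function theorem we can fix small $\eps_0,c,\eta_0,r_0>0$ with the following property, for $|x|\leq\eta_0$ and $0\leq r\leq r_0$. The chains that start in $\B_{2c}$ and have all $|t_i|<\eps_0$ stay in $\B_{1/2}$, and any two points of $\B_{2c}$ are joined by one of them. We call these chains \emph{short}. We also require that $e_{x,r}\colon\B\to\M$ be a submersion for $r>0$, and that $\eta_0$ be smaller than the radius of $B'$.

\subsection{The radius of a germ}
We only consider admissible germs $\varphi$ at points $x$ with $|x|,|\varphi(x)|\leq\eta_0$.

\begin{defn}
The \emph{rescaling} of $\varphi$ at scale $r$ is $\Lambda=(\varphi,\bar\varphi)\circ e_{x,r}$. The \emph{radius} $r(\varphi)$ is the largest $r\leq r_0$ for which it extends to a holomorphic map $\B\to B'\times B'$.
\end{defn}

A rescaling is admissible for $e_{x,r}$, and it is \emph{real}: $\Lambda_2=\overline{\Lambda_1}$ at real points. Conversely, a real admissible map near a real point $u_0$ defines an admissible germ at $e_{x,r}(u_0)$.

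\begin{lem}\label{lem:harnack}
There is a constant $C$ such that $|d\log D|\leq C$ on $\B_c$, for all rescalings at scales $r\leq r(\varphi)$.
\end{lem}
\begin{proof}
Let $u$, $\hat u$ be consecutive vertices of a short chain. We apply Cauchy's estimates near $u$ and then integrate \eqref{eq:oder}, for $D$ or for the comparable function $\tilde D$. This bounds $|D|$ on a ball about $\hat u$ by a constant times its supremum on a given small ball about $u$. The new radius and the constant depend only on the old radius. After $m$ steps from the origin we obtain $\sup_{\B_{2c}}|D|\leq C\sup_{\B_c}|D|$.

So the functions $D/\sup_{\B_c}|D|$ form a normal family on $\B_{2c}$, and no limit vanishes identically. By Lemma~\ref{lem:D} and Hurwitz's theorem, no limit has zeros. The bound follows by compactness.
\end{proof}

\begin{lem}\label{lem:thick}
For each $r_1>0$ there are $\rho,C>0$ with the following properties. If $r(\varphi)\geq r_1$, then $\varphi$ extends to the ball $|Z-x|<\rho$ with values in $B'$, we have $|d\log D_\varphi|\leq C$ on the $\rho$-neighbourhood of $x$ in $\M$, and $|D_\varphi(x)|\geq1/C$.
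\end{lem}
\begin{proof}
The first two assertions follow from Lemma~\ref{lem:harnack} by taking local sections of the submersions $Z\circ e_{x,r_1}$ and $e_{x,r_1}$.

By \eqref{eq:classes}, the bounded function $\mathcal R(Z,\chi')=\bar\Phi'(\chi',f(Z))$ is independent of the branch $f$. It is therefore holomorphic for $|Z-x|<\rho$. For a pair of branches $F=(f,g)$ we have $g^\tau=\mathcal R(Z,g^\chi)$ on $\M$, so $F^*\bar\theta'=\mathcal R_Z\,dZ$. Comparing the coefficients of $dw$ in $\theta=T\,\Phi'_{\tau'}F^*\bar\theta'$, we get $1/D_f=\det\Phi'_{\tau'}\det\mathcal R_w$. Cauchy's estimates bound this near $x$.
\end{proof}

The hypothesis on models enters only through the next statement.

\begin{prop}\label{prop:holder}
If $M'$ contains no model of $M$, there are $C>0$ and $0<\alpha\leq1$ such that all rescalings at scales $r\leq r(\varphi)$ satisfy
\[
|\Lambda(u)-\Lambda(0)|\leq Cr^\alpha,\qquad u\in\B_c.
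\]
\end{prop}
\begin{proof}
Let $\mathcal A_{x,r}$ be the set of real maps $\Lambda$ on $\B_{2c}$ that are admissible for $e_{x,r}$ and have $|\Lambda_1(0)|\leq\eta_0$.

\emph{Step 1. The oscillation on $\B_c$ of the members of $\mathcal A_{x,r}$ tends uniformly to $0$ with $r$.} Otherwise there are $x_j\to x$, $r_j\to0$ and $\Lambda^j\in\mathcal A_{x_j,r_j}$ converging to a nonconstant real map $\Lambda$. By the maximum principle its values lie in $B'\times B'$, hence in $\mathcal Y$. Also $Y_a\Lambda_1=0$ for $a>n$. Write $e_j$ and $Y^j$ for the objects with parameters $(x_j,r_j)$. We claim that near $0$ the map $\Lambda$ factors through a submersion $\pi$ to the complexification of a model at $x$, which preserves real points and takes $Y_{n+1},\dots,Y_{2n}$ to a frame of $T^{0,1}$.

Suppose that the model is $M_x$. Let $\pi\colon\gn\to\gm(x)\otimes\C$ be the homomorphism taking $Y_a$ to the class of $L_a$. If $v\in\ker\pi$ is homogeneous of length $i$, then near $x$ we have $L_v=\sum_{|I|\leq i}h_IL_I$, where $L_I$ is a bracket of length $|I|$ and $h_I(x)=0$ for $|I|=i$. Hence
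\[
Y^j_v\Lambda^j=\sum_Ir_j^{\,i-|I|}(h_I\circ e_j)\,Y^j_I\Lambda^j\longrightarrow0,
\]
and $\Lambda$ is locally constant on the fibres of $\pi$.

Suppose instead that $k=1$ and that the kind $s_x$ at $x$ exceeds $2$. In normal coordinates at $x_j$, depending analytically on the centre, write $M$ as $\im w=\phi_j(z,\bar z,\re w)$. Let $\gamma_j$ be the largest modulus of a Taylor coefficient of degree at most $s_x$ of $\phi_j(r_jz,r_j\bar z,0)$. Then $\gamma_j\to0$ and $\gamma_j/r_j^{s_x}$ is bounded below. Along a subsequence, the maps $(z,w)\mapsto(z/r_j,w/\gamma_j)$ transform $M$ into hypersurfaces converging to a model $\im w=P(z,\bar z)$. They transform the $r_jL_a$ into fields converging to frames of its bundles $T^{1,0}$ and $T^{0,1}$. The transforms of the $e_j$ then converge to the required $\pi$, which is a submersion at $0$ because the model has kind at most $s$. This proves the claim.

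Thus $\Lambda_1$ gives a nonconstant CR map from a piece of a model to $\lambda'(U')$. Since $\lambda'$ is finite and proper, its complexification has local holomorphic lifts to $U'$ off a proper analytic subset, in particular near some real point. Such a lift is CR, because the fibres of $\lambda'$ are discrete. It takes real points to $M'$, because $\M'$ is the preimage of $\mathcal Y$. This contradicts the hypothesis.

\emph{Step 2. The rate of decay.} We use the following facts about globally subanalytic sets, which we call definable \cite{vdD}. They are closed under first-order definitions, and a definable function of $r>0$ that tends to $0$ with $r$ is $O(r^\alpha)$ for some $\alpha>0$. By Step 1, it suffices to place the restrictions of all rescalings in a single definable family of members of the $\mathcal A_{x,r}$.

Let $\Lambda$ be a rescaling and $u_0\in\B_{2c}\setminus(E_1\cup E_2)$. Take the jet of order $m\ell+1$ of a pair of branches at $u_0$. We propagate it along a short chain, losing $\ell$ derivatives on each link. On a link with $a>n$ the point $Z\circ e_{x,r}$ does not move, and we keep the jet of $f$. If this has order $l$, we choose at the end of the link an invertible $(l-\ell)$-jet $g$ such that
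\[
g(\zeta)\in\bar U',\qquad\bar\lambda'(g(\zeta))\notin\bar{\mathcal C},\qquad \sigma'(f^z,g)=S_f\ \text{ to order }l-\ell\text{ on }\M.
\]
By \eqref{eq:refl}, and because $\sigma'$ is an immersion at the point in question, the possible choices are exactly the jets of the branches of $\Lambda_2$. Links with $a\leq n$ are treated symmetrically.

Whenever this procedure reaches the end of the chain, $(\lambda'\circ f,\bar\lambda'\circ g)$ gives the value of $\Lambda$ there. It does reach the end if all vertices avoid $E_1\cup E_2$. That is true for $t=0$, hence for a dense set of times. So the graph of $\Lambda$ over $\B_{2c}$ is the relative closure of the set of endpoints and values so obtained. This set is given by one first-order formula, whose parameters are $x$, $r$, $u_0$ and the initial jet. Finally, being the graph of a member of $\mathcal A_{x,r}$ is a first-order condition, and we restrict the parameters by it.
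\end{proof}

\section{Germs of small radius}
In this section $M'$ contains no model of $M$. Let $\varphi_j$ be admissible germs at $x_j$ with
\[
x_j\to0,\qquad\varphi_j(x_j)\to0,\qquad r_j=r(\varphi_j)\to0.
\]
Let $\Lambda^j$ be the rescaling at scale $r_j$, with determinant $D^j$, and put $c_j=D^j(0)$. We write $e_j$ and $Y^j$ as before; they are defined on any given compact subset of $\gn$ for large $j$. By Proposition~\ref{prop:holder}, $\Lambda^j\to0$ on $\B_c$. By Lemma~\ref{lem:harnack} we may pass to a subsequence along which $D^j/c_j$ converges on $\B_c$ to a function $\Delta$ with $\Delta(0)=1$.

\begin{lem}
The function $\Delta$ is a polynomial on $\gn$, and $Y_a^\nu\Delta=0$ for all $a$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:D}, also $\tilde D^j/c_j\to\Delta$. So \eqref{eq:oder} gives $Y_a^\nu\Delta=0$ for all $a$. We conclude as in \cite{AL}. Since $\ad Y_a$ is locally nilpotent on the enveloping algebra $U(\gn)$, each $Y_a$ is locally nilpotent on $U(\gn)\Delta$. The composition of $\Delta$ with \eqref{eq:word} has the Taylor series
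\[
\sum_\beta\frac{t^\beta}{\beta!}\,Y_{a_1}^{\beta_1}\cdots Y_{a_\mu}^{\beta_\mu}\Delta(0),
\]
which is therefore finite. Its part of degree $i$ comes from the weighted homogeneous part $\Delta_i$ of $\Delta$. As \eqref{eq:word} is dominant, $\Delta_i=0$ for large $i$.
\end{proof}

Let $\Omega=\{\Delta\neq0\}\subset\gn$. Consider sequences of maps $\Lambda^j$, admissible for $e_j$ and defined for large $j$ on a common neighbourhood of a point of $\Omega$. Call such a sequence \emph{tame} if $\Lambda^j\to0$ and $D^j/c_j\to\Delta$ uniformly there. Two tame sequences have the same germ if they agree on a fixed neighbourhood for large $j$. The germs form an \'etale space $\mathcal E\to\Omega$. It is nonempty, and it is Hausdorff by the identity theorem.

\begin{lem}\label{lem:cover}
The map $\mathcal E\to\Omega$ is a covering.
\end{lem}
\begin{proof}
We first show that a tame germ at $u$ extends along any disc $\{u\cdot(tY_a):|t|\leq\eps\}$ contained in $\Omega$. By symmetry let $a>n$. Take a small transversal $W$ to $Y_a$ at $u$, and use the coordinates $(v,t)\mapsto\exp(tY_a^j)(v)$ for $v\in W$ and $|t|<\eps'$, with $\eps'$ slightly larger than $\eps$. They converge to coordinates on a relatively compact neighbourhood of the disc in $\Omega$. The maps $\Lambda^j$ are given for $|t|\leq\eps_1$, with $\eps_1>0$ fixed. The component $\Lambda^j_1$ is independent of $t$, so it extends.

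Let $v\in W$ lie outside the set $E_1$ of $\Lambda^j$, and let $f$ be a branch at $v$. By Lemma~\ref{lem:D} and \eqref{eq:refl}, for $|t|\leq\eps_1$ we have
\[
D_f/c_j\to\Delta(v\cdot(tY_a)),\qquad (D_f/c_j)^{2\ell}S_f\to0,
\]
uniformly in $v$ and $f$. By Lemma~\ref{lem:ode} the left-hand sides are holomorphic for $|t|<\eps'$ and solve \eqref{eq:oder}, whose coefficients tend to $0$. So both limits hold for $|t|<\eps'$. Since $\Delta$ is bounded away from $0$, we get $S_f\to0$ there.

By the identity theorem $S_f$ stays in the image of $\sigma'$. Then, by \eqref{eq:Theta}, $\Theta'\circ S_f$ is a holomorphic extension of $\Lambda^j_2$, necessarily independent of $f$, and it tends uniformly to $0$. Riemann's theorem extends it over the excluded values of $v$. The extended sequence is tame.

Now let $O\subset\Omega$ be a small ball, and consider chains for $r=0$. The implicit function theorem gives a holomorphic map $t(u,u')$ on $O\times O$, with $t(u,u)=t^0$, such that the chain from $u$ with times $t(u,u')$ ends at $u'$. If $t^0$ and $O$ are small, each link lies in a disc as above. Given $\xi\in\mathcal E$ over $u\in O$, all these chains therefore lift to paths starting at $\xi$. By the monodromy theorem their endpoints form a continuous section over $O$. It passes through $\xi$, because the chain with times $t^0$ retraces itself. Thus $O$ is evenly covered.
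\end{proof}

\begin{lem}\label{lem:conn}
The set of real points of $\Omega$ is connected.
\end{lem}
\begin{proof}
Otherwise the real zeros of $\Delta$ contain a real hypersurface. Choose a point $u_*$ on it where $\{\Delta=0\}$ is smooth, and hence is its complexification. Since the $Y_a$ generate $\gn$, we may assume that some $Y_a$ with $a\leq n$ is transversal at $u_*$. Then so is its conjugate $Y_{n+a}$. Take holomorphic coordinates centred at $u_*$ in which $\{\Delta=0\}$ is a coordinate hyperplane $\{\xi=0\}$. By Lemma~\ref{lem:cover} and the connectedness of $\Omega$, there is a section $(\Lambda^j)$ of $\mathcal E$ over a half-ball $\{\re\xi>0\}$.

The map $\Lambda^j_1$ is constant along $Y^j_{n+a}/(Y^j_{n+a}\xi)$, and $\Lambda^j_2$ along $Y^j_a/(Y^j_a\xi)$. For a fixed small positive time, the flows of these fields carry a small ball about $u_*$ into a compact part of the half-ball. Hence $\Lambda^j$ extends admissibly to that ball, and $D^j$ has no zeros there by Lemma~\ref{lem:D}. On the complex integral curve of $Y^j_{n+a}$ through $u_*$, equation \eqref{eq:oder} shows that $D^j/c_j$ converges to $\Delta(u_*\cdot(tY_{n+a}))$ near $t=0$. This limit has an isolated zero at $t=0$, contrary to Hurwitz's theorem.
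\end{proof}

\begin{prop}\label{prop:ascent}
There is $K>2$ with the following property. Let $\varphi$ be an admissible germ at $x$, with $|x|$, $|\varphi(x)|$ and $r=r(\varphi)$ smaller than $1/K$. Then:
\begin{enumerate}
\item its rescaling at scale $r$ satisfies $\sup_{\B_c}|D/D(0)-1|\geq1/K$;
\item there is an admissible germ $\hat\varphi$, at a point $\hat x$, such that
\begin{gather*}
|\hat x-x|+|\hat\varphi(\hat x)-\varphi(x)|\leq Kr^\alpha,\\
2r\leq r(\hat\varphi)\leq Kr,\qquad |D_{\hat\varphi}(\hat x)|\geq2|D_\varphi(x)|.
\end{gather*}
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $\varphi_j$ is a counterexample for $K=j$, and apply the preceding lemmas. It suffices to prove (1) and (2) for large $j$ with a constant independent of $j$.

If $\Delta$ were constant, then $\Omega=\gn$. Lemma~\ref{lem:cover} would extend $\Lambda^j$ to $\B_2$ with values near $0$, contrary to the definition of $r_j$. So $\Delta$ is not constant, and (1) follows.

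Let $\Delta_q$, with $q\geq1$, be the highest weighted homogeneous part of $\Delta$, and $v$ a real point with $\Delta_q(v)\neq0$. As $R\to\infty$ we have $R^{-q}\Delta((\delta_Rv)\cdot u)\to\Delta_q(v)$ uniformly for $u\in\B_3$. Fix $u_0=\delta_Rv$ such that $|\Delta|>3$ on $u_0\cdot\B_3$. By Lemmas~\ref{lem:cover} and~\ref{lem:conn}, the sequence $(\Lambda^j)$ continues along a real path from $0$ to $u_0$, and then over $u_0\cdot\B_3$. It remains real along the path. So it defines admissible germs $\hat\varphi_j$ at $\hat x_j=e_j(u_0)$. For large $j$ we have $|D_{\hat\varphi_j}(\hat x_j)|\geq2|c_j|$, and $r(\hat\varphi_j)\geq2r_j$ by \eqref{eq:centre}.

If $r(\hat\varphi_j)/r_j$ were unbounded, Lemma~\ref{lem:harnack} at scale $r(\hat\varphi_j)$ would make $\Delta$ constant near $u_0$. Hence this quotient is bounded.

Clearly $|\hat x_j-x_j|=O(r_j)$. Let $u_1$ be any point of the path. By \eqref{eq:centre}, the germs defined at $e_j(u_1)$ have radius at least $\eps r_j$, for some $\eps>0$ independent of $j$. Proposition~\ref{prop:holder} then shows that the oscillation of $\Lambda^j$ on a fixed neighbourhood of $u_1$ is $O(r_j^\alpha)$. Finitely many such neighbourhoods cover the path, so $|\hat\varphi_j(\hat x_j)-\varphi_j(x_j)|=O(r_j^\alpha)$.
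\end{proof}

\section{The germ theorem}
We now assume that neither of $M$, $M'$ contains a model of the other. All the previous results then apply also to the pair $(M',M)$, whose constants and determinants we mark with a prime.

\subsection{Bounding the determinant}
\begin{lem}\label{lem:top}
There is $\eta_1>0$ such that, for each $r_1>0$, the numbers $|D_\varphi(x)|$ are bounded over all admissible germs with $|x|,|\varphi(x)|<\eta_1$ and $r(\varphi)\geq r_1$.
\end{lem}
\begin{proof}
Let $f$ be a branch of $\varphi$ at a generic point $y\in M$ very close to $x$. Then $\psi=\lambda\circ f^{-1}$ is an admissible germ at $y'=f(y)$ for the pair $(M',M)$. Both $y'$ and $\psi(y')$ are small with $\eta_1$. It suffices to bound $r'=r(\psi)$ from below in terms of $r_1$. Indeed Lemma~\ref{lem:thick} then bounds $|D'_\psi(y')|$ from below, so \eqref{eq:ratio} and Lemma~\ref{lem:D} bound $|D_\varphi(y)|$ from above.

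Suppose that $r'$ can be arbitrarily small. Let $\Lambda'$ be the rescaling of $\psi$ at scale $r'$, with submersion $e'$, exceptional sets $E_1'$, $E_2'$ and determinant $D'$. Continue $G=(f^{-1},\bar f^{-1})\circ e'$ as a pair of branches along all paths in $\B'_{c'}\setminus(E'_1\cup E'_2)$. By Proposition~\ref{prop:holder} the oscillation of $\Lambda'$ tends to $0$ with $r'$. Since $\lambda$ is finite and proper, the connected set of values of $G$ has diameter tending to $0$. It therefore lies in the neighbourhood of $x$ given by Lemma~\ref{lem:thick}, and $D_\varphi\circ G/D_\varphi(y)\to1$ uniformly.

The identity $(\varphi,\bar\varphi)\circ G=(\lambda'\times\bar\lambda')\circ e'$ persists under continuation. So at generic points the inverses of the continued branches are branches of $(\varphi,\bar\varphi)$. By \eqref{eq:ratio} and Lemma~\ref{lem:D}, the product $D'\cdot(D_\varphi\circ G)$ is within $1/(10K')$ of $1$, provided that $\eta_1$ and $r'$ are small. This choice of $\eta_1$ does not involve $r_1$. For small $r'$ we get $\sup|D'/D'(0)-1|<1/K'$ on $\B'_{c'}$, contrary to Proposition~\ref{prop:ascent}(1).
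\end{proof}

\begin{prop}\label{prop:bound}
There are $\eta,\beta,C>0$ such that $|D_\varphi(x)|\leq C\,r(\varphi)^\beta$ for all admissible germs with $|x|,|\varphi(x)|<\eta$.
\end{prop}
\begin{proof}
We may assume that $\eta_1<1/K$. Put $\eta=\eta_1/2$, and choose $r_1<1/K$ with $K\sum_{i\geq0}(2^{-i}r_1)^\alpha<\eta$. Starting from $\varphi$, apply Proposition~\ref{prop:ascent}(2) repeatedly, as long as the radius is smaller than $r_1$. The radius at least doubles at each step. So the base points and the values move by less than $\eta$ in total, and the process stops after some number $q\geq0$ of steps. We have $K^qr(\varphi)\geq r_1$. Lemma~\ref{lem:top}, applied to the last germ, gives $2^q|D_\varphi(x)|\leq C$. The assertion follows with $\beta=\log2/\log K$.
\end{proof}

\subsection{Conclusion}
A \emph{holomorphic correspondence} over a domain $V$, with values in $U'$, is a closed analytic subset of $V\times U'$ of pure dimension $N$ whose projection to $V$ is finite and proper. We also require its values over points of $M$ to lie in $M'$.

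\begin{thm}\label{thm:main}
Let $M$ and $M'$ be real-analytic CR manifolds of the same type $(n,k)$, essentially finite and of finite type at every point. Assume that neither contains a model of the other. Let $p\in M$, $p'\in M'$, and let $U'$ be a neighbourhood of $p'$ in the ambient complex manifold.

Then there are ambient neighbourhoods $V$ of $p$ and $V'$ of $p'$ such that every local equivalence $f\colon(M,x)\to(M',x')$ with $x\in V$ and $x'\in V'$ extends to a holomorphic correspondence over $V$ with values in $U'$. If $M'$ is finitely nondegenerate at $p'$, then $f$ extends to a holomorphic map $V\to U'$.
\end{thm}
\begin{proof}
Take normal coordinates at $p$ and $p'$, and shrink $U'$ as in \S\ref{s:segre}. Put $\varphi=\lambda'\circ f$ and $\psi=\lambda\circ f^{-1}$. If $x$ and $x'$ are small, then \eqref{eq:ratio} and Lemma~\ref{lem:D}, used at generic nearby points, and Proposition~\ref{prop:bound} give
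\[
\tfrac14\leq|D_\varphi(x)|\,|D'_\psi(x')|\leq C\,r(\varphi)^\beta\cdot C'\,(r_0')^{\beta'}.
\]
So $r(\varphi)$ is bounded below independently of $f$. By Lemma~\ref{lem:thick}, $\varphi$ extends to a ball about $x$ of fixed radius. This ball contains $V$, if $V$ is a small ball about $p$. The required correspondence is the irreducible component of $\{(Z,Z')\in V\times U':\lambda'(Z')=\varphi(Z)\}$ containing the graph of $f$. If $M'$ is finitely nondegenerate at $p'$, then $\lambda'$ is an embedding and this set is a graph.
\end{proof}

We say that $f$ \emph{continues as a correspondence} along a path if the path is divided into finitely many consecutive arcs, with irreducible correspondences over neighbourhoods of them, such that the first contains the graph of $f$ and consecutive ones share an $N$-dimensional germ over the common endpoint.

\begin{cor}\label{cor:paths}
Let $M$, $M'$ be as in Theorem~\ref{thm:main}, with $M'$ compact. Then every local equivalence $(M,x)\to(M',x')$ continues along every path in $M$ starting at $x$:
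\begin{enumerate}
\item as a correspondence, in general;
\item as a holomorphic map, if $M'$ is finitely nondegenerate;
\item as a local equivalence, if $M$ and $M'$ are finitely nondegenerate.
\end{enumerate}
In the last case, if both manifolds are compact and connected, it induces a CR isomorphism of their universal coverings.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main} and compactness there is $\rho>0$ such that a local equivalence at a point within distance $\rho$ of a point $p$ of the path extends over the $\rho$-ball about $p$. Divide the path into arcs of diameter less than $\rho$. An irreducible germ of a correspondence over an endpoint contains graphs of local equivalences at generic nearby points of $M$. Extending one of them gives the next correspondence. This proves (1) and (2).

For (3), let $f$ be a continued germ at $p$. Apply the theorem at $(f(p),p)$ to the inverse of $f$ at a generic nearby point. We obtain a holomorphic left inverse of $f$ near $p$. The last assertion is the monodromy theorem for $f$ and $f^{-1}$.
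\end{proof}

Part (2), with Proposition~\ref{prop:cases}(4), gives the continuation across weakly pseudoconvex points announced in the introduction.

\begin{cor}\label{cor:groups}
Let $M$ be finitely nondegenerate and of finite type, and suppose that it contains no model of itself. Then for every $p\in M$ the elements of the stability group $\Aut(M,p)$ extend to a common neighbourhood of $p$. This group is compact, and it acts linearly in suitable holomorphic coordinates. If $M$ is compact, so is its group of CR automorphisms.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main} the elements of $\Aut(M,p)$ extend to a bounded family of maps on $V$. Montel's theorem, applied to them and to their inverses, shows that they form a compact topological group. In coordinates centred at $p$, Cartan's Haar average $h=\int dg(0)^{-1}\circ g\,d\mu(g)$ is tangent to the identity and satisfies $h\circ g=dg(0)\circ h$ for all $g$ in the group. For compact $M$, cover $M\times M$ by finitely many sets $V\times V'$ and apply Montel's theorem again.
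\end{proof}

\section{An example}
In higher codimension our hypothesis cannot be replaced by the requirement that $M$ is not locally a quadric. The product of $S^3$ with a nonspherical hypersurface already has noncompact, nonlinearizable stability groups. We now show that for hypersurfaces with weakly pseudoconvex points it cannot be replaced by nonsphericity. We apply a quotient construction in the spirit of Burns and Shnider \cite{BS} to a domain of the kind studied by Bedford and Pinchuk \cite{BP}.

\begin{exam}
Let $P(z)=|z_1|^4+|z_1z_2|^2+|z_2|^4$ and
\[
M=\{(z,w)\in\C^2\times\C: P(z)+|w|^2=1\}.
\]
This compact hypersurface is the preimage of $S^7$ under $h=(z_1^2,z_1z_2,z_2^2,w)$, which is an immersion for $z\neq0$. So $M^\circ=M\setminus\{z=0\}$ is strictly pseudoconvex. It is nowhere spherical. Indeed the image of a local CR immersion of $S^5$ in $S^7$ lies in a complex affine hyperplane \cite{We,Hu}, whereas $1$ and the components of $h$ are linearly independent.

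Take a torsion-free cocompact Fuchsian group of the unit disc $\mathbb D$. Let $\Gamma$ consist of the maps
\[
(z,w)\longmapsto\big(\gamma'(w)^{1/4}z,\ \gamma(w)\big),
\]
where $\gamma$ runs over that group and all four choices of the root are allowed. The group $\Gamma$ acts freely and properly discontinuously on $(\C^2\setminus\{0\})\times\mathbb D$. It preserves $M^\circ$, because $1-|\gamma(w)|^2=|\gamma'(w)|(1-|w|^2)$. Thus $M'=\Gamma\backslash M^\circ$ is a compact, nonspherical, strictly pseudoconvex real-analytic hypersurface in a complex manifold, and the projection $f\colon M^\circ\to M'$ is a local equivalence at every point.

Every neighbourhood of a point of $\partial\mathbb D$ contains a fundamental domain of the Fuchsian group. So the cluster set of $f$ at each point of the circle $M\cap\{z=0\}$ is all of $M'$. As this circle does not locally disconnect $M$, the map $f$ continues along no path that reaches it. In agreement with Corollary~\ref{cor:paths}, a Cayley transform shows that $M'$ is locally equivalent to $\im w=P(z)$, which is a model of $M$ at the points of the circle.
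\end{exam}

\end{document}
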